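\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{teor}{Theorem}[section]
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{fact}[teor]{Fact}
\newtheorem{defin}[teor]{Definition}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{remark}[teor]{Remark}
\newtheorem{question}[teor]{Question}
\newtheorem*{claim}{Claim}

\newcommand{\C}{{\mathfrak C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\FF}{{\mathbb F}_2}
\newcommand{\rest}{\!\upharpoonright}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\autf}{Autf}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\vol}{vol}

\title{A trichotomy for Borel cardinalities of Lascar strong types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

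\begin{abstract}
We study the Borel cardinality of the relation $E_L$ of having the same Lascar strong type, restricted to a complete type or to a Kim--Pillay strong type in a countable theory $T$. We prove that this relation is smooth, or Borel bireducible with $E_0$, or not classifiable by countable structures. Thus $E_0$ is the only non-smooth countable Borel equivalence relation which occurs. This refutes the conjecture of Krupi\'nski, Pillay and Solecki that all non-smooth $K_\sigma$ equivalence relations occur. The same trichotomy holds for $\gal_L(T)$ and for $G^{00}/G^{000}$. For the proof, we use the Ellis group of $T$ to show that every space of strong types on a complete type has the Borel cardinality of a coset space of a compact metrizable group, as was known under NIP. We also deduce that no such space is bireducible with the universal countable or the universal treeable Borel equivalence relation.
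\end{abstract}

\maketitle

\section{Introduction}

Our aim is to understand which degrees of complexity are attained by spaces of strong types. We show that for Lascar strong types there is a large gap immediately above the first non-trivial degree, and that this gap is explained by the Ellis group of the theory.

Recall that an equivalence relation $E$ on a standard Borel space is {\em Borel reducible} to another one $F$, written $E\leq_B F$, if some Borel map $f$ satisfies $xEy\iff f(x)Ff(y)$. If also $F\leq_B E$, we write $E\sim_B F$ and say that $E$ and $F$ have the same {\em Borel cardinality}. The other notions used below are recalled in Section \ref{sec: prelim}.

The relation $E_L$ of having the same Lascar strong type is the finest bounded invariant equivalence relation, and the Kim--Pillay relation $E_{KP}$ is the finest bounded $\emptyset$-type-definable one. If $Y$ is a class of $E_{KP}$, then the logic topology on $Y/E_L$ is trivial. Krupi\'nski, Pillay and Solecki \cite{KPS13} showed that, for a countable theory, $Y/E_L$ nevertheless has a well-defined Borel cardinality, which is that of a $K_\sigma$ equivalence relation. Their examples gave $E_0$ and $\ell^\infty$, the least and the greatest non-smooth $K_\sigma$ relations. They made two conjectures: that $Y/E_L$ is smooth only when it is a point, and that every non-smooth $K_\sigma$ equivalence relation has the Borel cardinality of some $Y/E_L$. The first was proved by Kaplan, Miller and Simon \cite{KMS14}, and extended to other strong types in \cite{KM14,KPR18}. To the best of our knowledge, the second has remained open.

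The main tool in this subject is the {\em Ellis group} of the flow of $\aut(\C)$ on a space of types over a monster model $\C$. It maps onto the Lascar Galois group $\gal_L(T)$ \cite{KPR18}, and it is independent of $\C$ \cite{KNS19,Hru19}. Krupi\'nski and Portillo \cite{KP25}, whose paper is our starting point, proved this independence for the maximal WAP and tame quotients of the flow. Most of the finer results on Ellis groups assume tameness, that is, NIP (see e.g. \cite{CGK26,BZ24,HK26}). In particular, Krupi\'nski and Rzepecki \cite{KR20} presented every space of strong types on a complete type as a topological quotient of a compact Polish group, and proved under NIP that this presentation preserves Borel cardinality.

From now on, $T$ is a countable complete theory, and $X$ is the set of realizations of a complete type over $\emptyset$ in countably many variables. A {\em strong type} on $X$ is a bounded invariant equivalence relation $E$ on $X$. By a {\em block} of $E$ we mean a class of some $\emptyset$-type-definable equivalence relation on $X$ containing $E$. So $X$ is always a block, and each Kim--Pillay strong type inside $X$ is a block of $E_L$.

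Our main result is the following.

\begin{teor}\label{thm: main}
Let $Y$ be a block of $E_L$. Exactly one of the following holds.
\begin{enumerate}
\item $E_L\rest_Y$ is smooth.
\item $E_L\rest_Y\ \sim_B E_0$.
\item $E_L\rest_Y$ is not classifiable by countable structures. In particular, it is not Borel reducible to any countable Borel equivalence relation.
\end{enumerate}
\end{teor}

By \cite{KMS14}, the first case means that $E_L$ and $E_{KP}$ agree on $Y$. The examples from \cite{KPS13} show that the other two cases occur. The universal countable Borel equivalence relation $E_\infty$ is induced by the shift action of the free group $\FF$ on $2^{\FF}$, so it is $K_\sigma$. Since it is not reducible to $E_0$, we obtain:

\begin{cor}\label{cor: KPS}
Every countable Borel equivalence relation which is bireducible with some $E_L\rest_Y$ is hyperfinite. In particular, the second conjecture of Krupi\'nski, Pillay and Solecki is false.
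\end{cor}

The first step of the proof removes NIP from the theorem of Krupi\'nski and Rzepecki. For a subgroup $H$ of a compact metrizable group $K$, let $E_{K/H}$ be the relation $x^{-1}y\in H$ on $K$.

\begin{teor}\label{thm: model}
There are a compact metrizable group $K$ and an epimorphism $\rho\colon K\to\gal_L(T)$ with the following property. Let $E$ be a strong type on $X$, let $Y$ be a block of $E$, and let $a\in Y$. Let $K_Y$ and $H$ be the stabilizers in $K$ of $Y$ and of $[a]_E$, respectively. Then $K_Y$ is closed and
$$E\rest_Y\ \sim_B E_{K_Y/H}.$$
If $E=E_L$, then $H$ is $\sigma$-compact.
\end{teor}

If $E_L\rest_Y$ is classifiable by countable structures, then $H$ turns out to carry a locally compact topology. Two facts from model theory then restrict this locally compact group. Since Lascar strong automorphisms form a normal subgroup, the elements of $\ker\rho$ have relatively compact conjugacy classes in $H$. Since the construction of $K$ can be repeated after naming $a$, the closure of $\ker\rho$ is cocompact in $H$. These two properties force polynomial growth on the compactly generated open subgroups of $H$, and hyperfiniteness follows from \cite{BY25,CJMST23}.

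Theorem \ref{thm: main} fails for arbitrary strong types (Remark \ref{rem: example}). However, allowing them does not rescue the conjecture. Let $E_{\infty T}$ be the universal treeable countable Borel equivalence relation, that is, the restriction of $E_\infty$ to the free part of the shift.

\begin{teor}\label{thm: general}
Let $E$ be any strong type on $X$, and let $Y$ be a block of $E$. If $E\rest_Y\ \leq_B E_\infty$, then $E_{\infty T}\not\leq_B E\rest_Y$. In particular, $E\rest_Y$ is bireducible with neither $E_\infty$ nor $E_{\infty T}$.
\end{teor}

Theorem \ref{thm: model} is proved in Section \ref{sec: model}. Section \ref{sec: lc} deals with subgroups of compact groups and uses no model theory. In Section \ref{sec: Lascar}, we deduce Theorem \ref{thm: main} and its versions for Galois groups and connected components. Theorem \ref{thm: general} is proved in Section \ref{sec: general}. One descriptive set-theoretic lemma is postponed to Appendix \ref{app}.

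\section{Preliminaries}\label{sec: prelim}

\subsection{Model theory}

We work in a monster model $\C$ of $T$. All tuples are countable. The group $\autf_L(\C)$ is the normal subgroup of $\aut(\C)$ generated by the pointwise stabilizers of small elementary substructures. Its orbits are the classes of $E_L$, and $\gal_L(T):=\aut(\C)/\autf_L(\C)$. We write $\bar\sigma$ for the image of $\sigma\in\aut(\C)$ in $\gal_L(T)$. Every strong type $E$ on $X$ contains $E_L$, so $\gal_L(T)$ acts transitively on $X/E$.

Let $M\prec\C$ be countable. Tuples with the same type over $M$ are $E_L$-equivalent. Hence a strong type $E$ induces an equivalence relation $E^M$ on the compact metrizable space $S_X(M)$, given by
$$\tp(b/M)\,E^M\tp(b'/M)\iff b\,E\,b'.$$
If $E$ is type-definable, then $E^M$ is closed. It follows that for every block $Y$ of any strong type, the set $S_Y(M):=\{\tp(b/M):b\in Y\}$ is closed.

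\begin{fact}[\cite{KPS13,KM14}]\label{fact: KPS}
The relation $E_L^M$ is $\sigma$-compact. If $Y$ is a block of a strong type $E$, then the Borel cardinality of $E^M\rest_{S_Y(M)}$ does not depend on $M$.
\end{fact}

All statements on the complexity of $E\rest_Y$ refer to $E^M\rest_{S_Y(M)}$.

Let $m$ enumerate $M$, and put
$$S:=\{\tp(\sigma(m)/M):\sigma\in\aut(\C)\}.$$
For $s=\tp(\sigma(m)/M)$, let $[s]:=\bar\sigma$. This is a well-defined surjection $S\to\gal_L(T)$, and $[s]=[s']$ if and only if $s\,E_L^M\,s'$. Indeed, $\sigma(m)\,E_L\,\sigma'(m)$ means that $\sigma'^{-1}\alpha\sigma$ fixes $M$ pointwise for some $\alpha\in\autf_L(\C)$, which is equivalent to $\bar\sigma=\bar\sigma'$.

\subsection{Topological dynamics}

Let $(G,Z)$ be a flow. Its {\em Ellis semigroup} $\mathcal E$ is the closure in $Z^Z$ of the set of maps given by elements of $G$. For each $\xi\in\mathcal E$, the map $\eta\mapsto\eta\xi$ is continuous. Fix a minimal left ideal $\M$ of $\mathcal E$ and an idempotent $u\in\M$. Then $u\M$ is a group with identity $u$, the {\em Ellis group} of the flow.

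For $A\subseteq u\M$, let $\cl_\tau(A)$ consist of those $\eta\in u\M$ which are limits in $\mathcal E$ of nets $(g_i\alpha_i)$ with $g_i\in G$, $\alpha_i\in A$ and $g_i\to u$. This is the closure operator of the {\em $\tau$-topology}.

\begin{fact}[{\cite[Chapter IX]{Gla76}}; see also \cite{KPR18}]\label{fact: tau}
The $\tau$-topology is quasi-compact. The intersection $\Delta$ of the $\tau$-closures of all $\tau$-neighborhoods of $u$ is a normal subgroup of $u\M$, and $u\M/\Delta$ with the quotient topology is a compact Hausdorff topological group.
\end{fact}

\subsection{Borel equivalence relations}

Our general references are \cite{Kec95,Gao09}. An equivalence relation is {\em smooth} if it is Borel reducible to equality on $2^\omega$. It is {\em classifiable by countable structures} if it is Borel reducible to the orbit relation of a continuous action of $S_\infty$ on a Polish space. A Borel equivalence relation is {\em countable} if its classes are countable, and {\em hyperfinite} if it is an increasing union of a sequence of Borel equivalence relations with finite classes. A relation is {\em essentially countable} if it is Borel reducible to a countable one; such relations are classifiable by countable structures.

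The relation $E_0$ is eventual equality on $2^\omega$. A countable Borel equivalence relation is hyperfinite if and only if it is Borel reducible to $E_0$ \cite{DJK94}. If $E\leq_B E_0$, then either $E$ is smooth or $E\sim_B E_0$, and not both \cite{HKL90}.

\begin{fact}[Arsenin--Kunugui, {\cite[Theorem 18.18]{Kec95}}]\label{fact: AK}
Let $W,Z$ be Polish spaces, and let $P\subseteq W\times Z$ be a Borel set whose sections $P_w$ are all $\sigma$-compact. Then the projection of $P$ to $W$ is Borel, and there is a Borel function on it whose graph is contained in $P$.
\end{fact}

A graph has {\em polynomial growth} if one polynomial in $r$ bounds the sizes of all its balls of radius $r$. Borel graphs of polynomial growth have finite Borel asymptotic dimension by \cite{BY25}. Combined with the union theorem of \cite{CJMST23}, this gives:

\begin{fact}\label{fact: BY}
If $\mathcal G_1\subseteq\mathcal G_2\subseteq\cdots$ are Borel graphs of polynomial growth on a standard Borel space, then the connectedness relation of $\bigcup_n\mathcal G_n$ is hyperfinite.
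\end{fact}

The following condition lets us treat essential countability and classifiability together.

\begin{defin}\label{def: marked}
An equivalence relation $E$ on a standard Borel space $Z$ is {\em countably marked} if there are Borel maps $c,c_0,c_1,\dots$ from $Z$ to a standard Borel space such that for all $z,z'\in Z$
$$c(z)=c(z')\ \Longrightarrow\ z\,E\,z'\ \Longrightarrow\ c(z')\in\{c_n(z):n<\omega\}.$$
\end{defin}

Essentially countable relations are countably marked, because every countable Borel equivalence relation is induced by a Borel action of a countable group. The next lemma is a variant of a theorem of Hjorth and Kechris \cite{HK96} on orbit equivalence relations. We need it for relations not known to come from an action, so a proof is given in Appendix \ref{app}.

\begin{lema}\label{lem: HK}
If a $\sigma$-compact equivalence relation on a compact metrizable space is classifiable by countable structures, then it is countably marked.
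\end{lema}

\subsection{Locally compact groups}

We abbreviate ``locally compact second countable'' to {\em lcsc}. Recall that Borel homomorphisms between Polish groups are continuous \cite[Theorem 9.10]{Kec95}.

\begin{fact}[Mackey--Weil, {\cite[Theorem 7.1]{Mac57}}]\label{fact: MW}
Suppose that a standard Borel group carries a Borel probability measure whose family of null sets is invariant under right translations. Then it has an lcsc group topology inducing its Borel structure.
\end{fact}

\begin{fact}[\cite{Kec92}]\label{fact: section}
For every Borel right action of an lcsc group on a standard Borel space, there are a Borel set $\Sigma$ meeting every orbit and a neighborhood $U$ of the identity such that $xU\cap\Sigma=\{x\}$ for all $x\in\Sigma$.
\end{fact}

\begin{fact}\label{fact: groups}
Let $G$ be a compactly generated locally compact group.
\begin{enumerate}
\item Every closed cocompact subgroup of $G$ is compactly generated \cite{CH16}.
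\item If all conjugacy classes of $G$ are relatively compact, then so is the commutator subgroup of $G$ \cite{GM71}.
\item If $G$ has a closed cocompact normal subgroup whose commutator subgroup is relatively compact, then $G$ has {\em polynomial growth}: for every compact $U\subseteq G$, the Haar measure of $U^r$ is bounded by a polynomial in $r$ \cite{Gui73}.
\end{enumerate}
\end{fact}

The last item holds because compactly generated abelian groups have polynomial growth, and this property is unaffected by compact normal subgroups and by compact quotients.

\section{Spaces of strong types are coset spaces of compact groups}\label{sec: model}

The epimorphism from $u\M/\Delta$ to $\gal_L(T)$ is due to \cite{KPR18}, and the existence of a metrizable compact group mapping onto $\gal_L(T)$ to \cite{KR20}. What we need in addition is that the epimorphism is described by a compact relation. We give the whole construction.

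\begin{prop}\label{prop: relation}
There are a compact metrizable group $K$, an epimorphism $\rho\colon K\to\gal_L(T)$, and a compact set $R\subseteq K\times S$ projecting onto $K$ such that $\rho(k)=[s]$ for all $(k,s)\in R$.
\end{prop}

\begin{proof}
Put
$$D:=\{(\tp(\sigma(m)/M),\tp(\sigma'(m)/M),\tp(\sigma\sigma'(m)/M)):\sigma,\sigma'\in\aut(\C)\}.$$
This is the set of triples of types over $M$ of tuples $b_1,b_2,b_3$ satisfying $b_2\equiv m$ and $mb_2\equiv b_1b_3$. These conditions are type-definable over $M$, so $D$ is closed in $S^3$. If $(s_1,s_2,s_3)\in D$, then $[s_1][s_2]=[s_3]$.

Let $S_m(\C)$ be the space of complete types over $\C$ extending $\tp(m)$. Take $\mathcal E$, $\M$, $u$ and $\Delta$ for the flow $(\aut(\C),S_m(\C))$. Define a continuous map $e\colon\mathcal E\to S$ by
$$e(\eta):=\eta(\tp(m/\C))\rest_M.$$
Let $\sigma\in\aut(\C)$ and $q\in S_m(\C)$. If $b$ realizes the restriction of $q$ to $M\cup\sigma^{-1}[M]$, then $\sigma(b)$ realizes $\sigma(q)\rest_M$. Thus $(e(\sigma),q\rest_M,\sigma(q)\rest_M)\in D$. Taking $q=\xi(\tp(m/\C))$ and letting $\sigma$ tend to $\eta$, we get
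\begin{equation}\label{eq: D}
(e(\eta),e(\xi),e(\eta\xi))\in D\quad\text{for all }\eta,\xi\in\mathcal E.
\end{equation}
Hence $r(\eta):=[e(\eta)]$ is a semigroup homomorphism $\mathcal E\to\gal_L(T)$. In particular, $r(u)=1$. As $r(u\sigma u)=\bar\sigma$, the group $u\M$ is mapped onto $\gal_L(T)$.

\begin{claim}
If a net $(\eta_i)$ in $u\M$ converges to $\eta$ in the $\tau$-topology and $e(\eta_i)\to s$ in $S$, then $r(\eta)=[s]$.
\end{claim}

\begin{proof}[Proof of claim]
The set $B:=\{s'\in S:(e(u),s',e(\eta))\in D\}$ is closed. Let $C$ be a closed neighborhood of $s$. Then $\eta\in\cl_\tau(u\M\cap e^{-1}[C])$. So $\eta=\lim\sigma_j\alpha_j$, where $\sigma_j\to u$ and $e(\alpha_j)\in C$. Passing to a subnet, we may assume that $e(\alpha_j)\to s'\in C$. By (\ref{eq: D}), we have $(e(\sigma_j),e(\alpha_j),e(\sigma_j\alpha_j))\in D$, and so $s'\in B$. Thus $B$ meets every closed neighborhood of $s$, whence $s\in B$. Therefore $r(\eta)=r(u)[s]=[s]$.
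\end{proof}

If $\eta\in\Delta$, then some net $(\eta_i)$ converges in the $\tau$-topology to both $u$ and $\eta$. Pass to a subnet along which $e(\eta_i)$ converges. The claim gives $r(\eta)=r(u)=1$. Hence $r$ induces an epimorphism $\hat\rho$ from the compact Hausdorff group $\hat K:=u\M/\Delta$ to $\gal_L(T)$.

Let $\hat R$ be the closure of $\{(\eta\Delta,e(\eta)):\eta\in u\M\}$ in $\hat K\times S$. It projects onto $\hat K$. Suppose that $(\eta_i\Delta,e(\eta_i))\to(k,s)$. A subnet of $(\eta_i)$ has a $\tau$-limit $\eta$, and $\eta\Delta=k$ since $\hat K$ is Hausdorff. By the claim, $\hat\rho(k)=[s]$.

It remains to make the group metrizable. For closed $C\subseteq S$, let $\hat R^{-1}[C]$ be the closed set of points of $\hat K$ which are $\hat R$-related to a point of $C$. We choose closed sets $S=C_0\supseteq C_1\supseteq\cdots$ with diameters tending to $0$, and nonempty open sets $\hat K=U_0\supseteq U_1\supseteq\cdots$, so that
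$$\overline{U_{n+1}}\subseteq U_n\subseteq\hat R^{-1}[C_n].$$
For the inductive step, write $C_n$ as a finite union of closed sets of small diameter. Their preimages are closed and cover $U_n$, so one of them contains a nonempty open subset of $U_n$. Shrink this subset to get $U_{n+1}$.

The set $\bigcap_nU_n$ is a nonempty $G_\delta$. By compactness, all its points are $\hat R$-related to the unique point of $\bigcap_nC_n$, so $\hat\rho$ is constant on it. After translating, we see that $\ker\hat\rho$ contains the intersection of countably many neighborhoods of $1$. By the Peter--Weyl theorem, each of them contains the kernel of a continuous finite-dimensional representation. So $\ker\hat\rho$ contains a closed normal subgroup with metrizable quotient $K$. Let $\rho$ be the induced map, and let $R$ be the image of $\hat R$ in $K\times S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: model}]
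Take $K,\rho,R$ from Proposition \ref{prop: relation}. The set of pairs $(\tp(\sigma(m)/M),\tp(\sigma(a)/M))$, for $\sigma\in\aut(\C)$, is compact, being an image of the space of types over $M$ extending $\tp(ma)$. So the set
$$R_a:=\{(k,\tp(\sigma(a)/M)):\sigma\in\aut(\C),\ (k,\tp(\sigma(m)/M))\in R\}$$
is compact. It projects onto $K$, and if $(k,t)\in R_a$, then the realizations of $t$ lie in the class $\rho(k)\cdot[a]_{E_L}$.

It follows that the subgroup $K_Y$ is the projection of $R_a\cap(K\times S_Y(M))$, so it is compact. Similarly, the stabilizer of $[a]_{E_L}$ consists of the points which are $R_a$-related to a point of the $E_L^M$-class of $\tp(a/M)$. So it is $\sigma$-compact by Fact \ref{fact: KPS}.

Now let $P$ be the set of $(k,t)\in K_Y\times S_Y(M)$ such that the realizations of $t$ lie in $\rho(k)\cdot[a]_{E_L}$. This condition says that $(k,t')\in R_a$ for some $t'$ with $t'\,E_L^M\,t$. Hence $P$ is $\sigma$-compact. It clearly projects onto $K_Y$. It projects onto $S_Y(M)$, because $K$ acts transitively on $X/E_L$. For $(k,t),(k',t')\in P$, we have
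$$t\,E^M\,t'\iff\rho(k)\cdot[a]_E=\rho(k')\cdot[a]_E\iff k^{-1}k'\in H.$$
Fact \ref{fact: AK}, applied to $P$ and to its inverse, gives Borel reductions in both directions.
\end{proof}

\section{Classifiable coset spaces come from locally compact groups}\label{sec: lc}

In this section, $K$ is any compact metrizable group, and $\lambda$ is its Haar probability measure.

\begin{defin}
A subgroup $H\leq K$ is {\em locally compactable} if it has an lcsc group topology for which the inclusion into $K$ is continuous.
\end{defin}

Such a topology has the same Borel sets as the one induced from $K$. When $H$ is locally compactable, topological terms applied to subsets of $H$ refer to the lcsc topology, unless we write ``in $K$''.

The main implication of the next proposition is a form of a theorem of Feldman and Ramsay \cite{FR85} on free actions with countable sections. We include a direct proof under the hypothesis that we need.

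\begin{prop}\label{prop: lc}
For a Borel subgroup $H\leq K$, the following are equivalent:
\begin{enumerate}
\item $E_{K/H}$ is essentially countable.
\item $E_{K/H}$ is countably marked.
\item $H$ is locally compactable.
\end{enumerate}
If $H$ is $\sigma$-compact, they hold if and only if $E_{K/H}$ is classifiable by countable structures.
\end{prop}

\begin{proof}
$(1)\Rightarrow(2)$ was noted after Definition \ref{def: marked}.

$(3)\Rightarrow(1)$. Apply Fact \ref{fact: section} to the action of $H$ on $K$ by right translations. The resulting set $\Sigma$ meets each coset in a nonempty countable set. By Fact \ref{fact: AK}, we get $E_{K/H}\leq_B E_{K/H}\rest_\Sigma$.

$(2)\Rightarrow(3)$. Take $c,c_0,c_1,\dots$ as in Definition \ref{def: marked}. Define a pseudometric on $H$ by
$$d(g,g'):=\lambda\{x\in K:c(xg)\neq c(xg')\}.$$
For $g\in H$, let $n_g(x)$ be the least $n$ with $c(xg)=c_n(x)$. Then $d(g,g')\leq\lambda\{n_g\neq n_{g'}\}$. The space of Borel maps $K\to\omega$ is separable with respect to the latter distance, so $(H,d)$ is separable.

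Let $J$ be the relatively independent self-joining of $\lambda$ over $c$, that is, the probability measure on $K^2$ given by
$$J(A\times B)=\int\mathbb E(1_A\mid c)\,\mathbb E(1_B\mid c)\,d\lambda.$$
It concentrates on pairs $(x,y)$ with $c(x)=c(y)$. So its image $\nu_0$ under $(x,y)\mapsto x^{-1}y$ is a probability measure on $H$.

\begin{claim}
$|\nu_0(Cg)-\nu_0(Cg')|\leq d(g,g')$ for all Borel $C\subseteq H$ and $g,g'\in H$.
\end{claim}

\begin{proof}[Proof of claim]
Put $h:=g^{-1}g'$ and $A:=\{y:c(yh)=c(y)\}$. By invariance of $\lambda$, we have $\lambda(A)=\lambda(Ah)=1-d(g,g')$. If $B\subseteq A$ is Borel, then
$$\lambda(Bh\cap c^{-1}[W])=\lambda(B\cap c^{-1}[W])$$
for every Borel set $W$, so $\mathbb E(1_{Bh}\mid c)=\mathbb E(1_B\mid c)$. Thus the map $(x,y)\mapsto(x,yh)$ sends the restriction of $J$ to $K\times A$ to the restriction of $J$ to $K\times Ah$. Consequently,
$$J\{(x,y):y\in A,\ x^{-1}y\in Cg\}=J\{(x,y):y\in Ah,\ x^{-1}y\in Cg'\}.$$
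Each of $\nu_0(Cg)$ and $\nu_0(Cg')$ exceeds this common value by a number in the interval $[0,d(g,g')]$.
\end{proof}

Let $(g_n)_{n\geq1}$ be $d$-dense in $H$, and put $\nu(C):=\sum_n2^{-n}\nu_0(Cg_n)$. By the claim, $\nu(C)=0$ if and only if $\nu_0(Cg)=0$ for all $g\in H$. This condition is invariant under right translations of $C$. By Fact \ref{fact: MW}, the Borel structure of $H$ is induced by an lcsc group topology. The inclusion into $K$ is a Borel homomorphism, hence continuous.

Finally, if $H$ is $\sigma$-compact, then so is $E_{K/H}$, and the last assertion follows from Lemma \ref{lem: HK}.
\end{proof}

The following observation is classical (see \cite{GM71}).

\begin{lema}\label{lem: SIN}
Let $H\leq K$ be locally compactable, and let $H_0$ be a compactly generated open subgroup of $H$. Then $H_0$ has a compact symmetric neighborhood of $1$ invariant under conjugation by $H_0$.
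\end{lema}

\begin{proof}
Let $U$ be a compact symmetric neighborhood of $1$ generating $H_0$. The set $B:=\{gvg^{-1}:g,v\in U\}\setminus\operatorname{int}(U)$ is compact, hence closed in $K$, and $1\notin B$. Choose a closed, symmetric, conjugation invariant neighborhood $W$ of $1$ in $K$ disjoint from $B$. Then conjugation by any element of $U$ maps $U\cap W$ into itself. So $U\cap W$ is as required.
\end{proof}

\begin{teor}\label{thm: hyperfinite}
Let $H\leq K$ be locally compactable. Suppose that $H$ contains a normal subgroup $N$ of $K$ whose closure $N'$ in $H$ is cocompact in $H$. Then $E_{K/H}\leq_B E_0$.
\end{teor}

\begin{proof}
We first use the normality of $N$ in the whole of $K$.

\begin{claim}
The $H$-conjugacy class of each $n\in N$ is relatively compact in $H$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\overline H$ be the closure of $H$ in $K$. Write $H=\bigcup_{j<\omega}C_j$ with $C_j$ compact. The sets $B_j:=\{k\in\overline H:knk^{-1}\in C_j\}$ are closed in $K$. They cover $\overline H$, as $knk^{-1}\in N\subseteq H$ for all $k\in K$. By the Baire category theorem, some $B_j$ has nonempty interior in $\overline H$. Since $H$ is dense in the compact group $\overline H$, there are $h_1,\dots,h_l\in H$ with $\overline H=\bigcup_ih_iB_j$. So the class of $n$ is contained in the compact set $\bigcup_ih_iC_jh_i^{-1}$.
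\end{proof}

\begin{claim}
Every compactly generated open subgroup $H_0$ of $H$ has polynomial growth.
\end{claim}

\begin{proof}[Proof of claim]
Put $N_0:=N'\cap H_0$. The group $H_0/N_0$ is isomorphic to an open subgroup of $H/N'$, so it is compact. By Fact \ref{fact: groups}(1), $N_0$ is compactly generated.

The elements of $N_0$ whose $N_0$-conjugacy classes are relatively compact form a subgroup of $N_0$. By Lemma \ref{lem: SIN}, this subgroup is open, and hence closed. By the first claim, it contains $N\cap H_0$, which is dense in $N_0$ because $H_0$ is open. So it equals $N_0$. Now apply Fact \ref{fact: groups}(2) to $N_0$, and Fact \ref{fact: groups}(3) to $H_0$.
\end{proof}

Take $\Sigma\subseteq K$ and $U\subseteq H$ from Fact \ref{fact: section}. As in the proof of Proposition \ref{prop: lc}, we have $E_{K/H}\leq_B E_{K/H}\rest_\Sigma$. Let $U_1\subseteq U_2\subseteq\cdots$ be compact symmetric neighborhoods of $1$ with union $H$. Let $\mathcal G_n$ be the Borel graph on $\Sigma$ in which distinct $x,y$ are adjacent when $x^{-1}y\in U_n$. The connectedness relation of $\bigcup_n\mathcal G_n$ is $E_{K/H}\rest_\Sigma$.

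Choose a compact symmetric neighborhood $W\subseteq U_1$ of $1$ with $W^2\subseteq U$. As $y$ ranges over the $\mathcal G_n$-ball of radius $r$ around $x$, the sets $x^{-1}yW$ are pairwise disjoint subsets of $U_n^{r+1}$. Hence this ball has at most $\vol(U_n^{r+1})/\vol(W)$ elements, where $\vol$ is a left Haar measure on $H$. By the second claim, applied to the subgroup generated by $U_n$, the graph $\mathcal G_n$ has polynomial growth. So $E_{K/H}\rest_\Sigma$ is hyperfinite by Fact \ref{fact: BY}.
\end{proof}

\section{Applications to Lascar strong types and Galois groups}\label{sec: Lascar}

Let $Y$ be a block of $E_L$, and let $a\in Y$. By Fact \ref{fact: KPS}, we may assume that $M$ contains $a$. Take $K,\rho,R$ from Proposition \ref{prop: relation}. Let $H$ be the stabilizer of $[a]_{E_L}$ in $K$, and put $N:=\ker\rho$. Then $N\leq H\leq K_Y$. The next lemma supplies the remaining hypothesis of Theorem \ref{thm: hyperfinite}.

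\begin{lema}\label{lem: cocompact}
If $H$ is locally compactable and $N'$ is the closure of $N$ in $H$, then $H/N'$ is compact.
\end{lema}

\begin{proof}
Let $T_a$ be the countable theory obtained by naming $a$. Every Lascar strong automorphism in the sense of $T_a$ is also one in the sense of $T$. So the inclusion $\aut(\C/a)\leq\aut(\C)$ induces a homomorphism $\iota\colon\gal_L(T_a)\to\gal_L(T)$. Its image is exactly the stabilizer of $[a]_{E_L}$. Indeed, if $\sigma(a)\,E_L\,a$, then $\alpha\sigma$ fixes $a$ for some $\alpha\in\autf_L(\C)$.

Apply Proposition \ref{prop: relation} to $T_a$ and its model $M$, and compose the resulting epimorphism with $\iota$. The space playing the role of $S$ for $T_a$ is a closed subset of $S$. So we obtain a compact metrizable group $L$, a homomorphism $\theta\colon L\to\gal_L(T)$ with image $\rho[H]$, and a compact set $R'\subseteq L\times S$ projecting onto $L$ such that $\theta(l)=[s]$ for $(l,s)\in R'$.

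Consider $\Gamma:=\{(l,k)\in L\times K:\theta(l)=\rho(k)\}$. A pair $(l,k)$ belongs to $\Gamma$ if and only if there are $s,s'\in S$ with $(l,s)\in R'$, $(k,s')\in R$ and $s\,E_L^M\,s'$. Hence $\Gamma$ is $\sigma$-compact. By Fact \ref{fact: AK}, there is a Borel map $\varphi\colon L\to H$ with $\rho\circ\varphi=\theta$. Then $l\mapsto\varphi(l)N$ is an epimorphism $L\to H/N$. So $l\mapsto\varphi(l)N'$ is a Borel epimorphism from $L$ to the Polish group $H/N'$. It is therefore continuous, and $H/N'$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The three cases exclude each other. Suppose that $E_L\rest_Y$ is classifiable by countable structures. By Theorem \ref{thm: model}, so is $E_{K_Y/H}$, and $H$ is $\sigma$-compact. By Proposition \ref{prop: lc}, $H$ is locally compactable. By Lemma \ref{lem: cocompact}, we can apply Theorem \ref{thm: hyperfinite} to $N\leq H\leq K_Y$. We get
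$$E_L\rest_Y\ \sim_B E_{K_Y/H}\leq_B E_0.$$
Thus $E_L\rest_Y$ is smooth or bireducible with $E_0$.
\end{proof}

Let $\gal_0(T)$ be the kernel of the natural map $\gal_L(T)\to\gal_{KP}(T)$. For a $\emptyset$-definable group $G$, let $G^{000}$ and $G^{00}$ be its smallest invariant and smallest $\emptyset$-type-definable subgroups of bounded index. The Borel cardinalities of $G/G^{000}$ and $G^{00}/G^{000}$ are those of the coset relations induced on the corresponding spaces of types over $M$.

\begin{cor}
Each of $\gal_L(T)$, $\gal_0(T)$, $G/G^{000}$ and $G^{00}/G^{000}$ is smooth, or bireducible with $E_0$, or not classifiable by countable structures.
\end{cor}

\begin{proof}
By definition \cite{KPS13}, the Borel cardinalities of the first two groups are those of $E_L$ on the set of realizations of $\tp(m)$ and on $[m]_{E_{KP}}$.

For the other two, add a new sort $A$ with a regular action of $G$ and no further structure. Then $A$ is a complete type, and the classes of $E_L$ and $E_{KP}$ on $A$ are the orbits of $G^{000}$ and $G^{00}$, respectively \cite{GN08}. Fix $x_0\in A$. The map $g\mapsto gx_0$ identifies $S_G(M)$ with the space of types in $A$ over the countable model $(M,G(M)x_0)$. So Theorem \ref{thm: main} applies.
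\end{proof}

\section{Lascar strong types vs arbitrary strong types}\label{sec: general}

\begin{remark}\label{rem: example}
There is a strong type $E$ on a complete type such that $E^M$ is a countable Borel equivalence relation which is not hyperfinite.
\end{remark}

\begin{proof}
Let $K=\varprojlim K_n$ be the profinite completion of $\FF$, with each $K_n$ finite. Consider the structure whose sorts are the $K_n$ and one infinite pure set. Its functions are the projections $K_{n+1}\to K_n$ and all right translations of each $K_n$. The automorphisms act on the finite sorts as the left translations by elements of $K$. The coherent sequences form a complete type $X$, and $S_X(M)$ is naturally homeomorphic to $K$. The relation $E_{K/\FF}$ is a strong type on $X$. It is induced by a free action of $\FF$ preserving a probability measure, so it is not hyperfinite.
\end{proof}

We turn to Theorem \ref{thm: general}. Its prototype is Hjorth's theorem \cite{Hjo05} that the shift of $\FF$ cannot be reduced to a profinite action of a countable group. Our proof plays a small random perturbation of the shift against its spectral gap, an idea which comes from Popa's work \cite{Pop08} (see also \cite{CI10}).

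Let $\gamma_1,\gamma_2$ be free generators of $\FF$. A {\em Bernoulli shift} will mean the shift action on $B^{\FF}$ with the product measure, where $B$ is a finite probability space. The following lemma is standard.

\begin{lema}\label{lem: gap}
There is $\kappa>0$ such that the following holds for every Bernoulli shift $(Z,\zeta)$ and every Borel map $\Phi$ from $Z$ to a standard Borel space. If $\Phi(\gamma_1z)=\Phi(\gamma_2z)=\Phi(z)$ outside a set of measure at most $\varepsilon$, then $\Phi$ is constant outside a set of measure at most $\kappa\varepsilon$.
\end{lema}

\begin{proof}
The representation of $\FF$ on the functions of mean zero in $L^2(\zeta)$ is a multiple of the regular representation. By non-amenability, these functions satisfy $\|\xi\|^2\leq\kappa_0\sum_i\|\gamma_i\xi-\xi\|^2$ with an absolute constant $\kappa_0$. Apply this to the centered indicators of $\Phi^{-1}[A]$, where $A$ ranges over a finite Borel partition of the target, and add up. We get
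$$1-\sum_A\zeta(\Phi^{-1}[A])^2\leq4\kappa_0\varepsilon.$$
Along a refining sequence of partitions separating points, the sum tends to the sum of the squared masses of the atoms of $\Phi_*\zeta$. The latter is at most the largest mass of a point. So $\kappa:=4\kappa_0$ works.
\end{proof}

Let $\mu$ be the uniform product measure on $\Omega:=2^{\FF}$. For $0<\delta<1/2$, let $\mu_\delta$ be the law of the pair $(x,x')$, where $x$ has law $\mu$, and $x'$ is obtained from $x$ by flipping each coordinate independently with probability $\delta$. Then $(\Omega^2,\mu_\delta)$ is a Bernoulli shift, and both its marginals are $\mu$. The two-function hypercontractive inequality \cite[Chapter 10]{OD14} gives
\begin{equation}\label{eq: hyper}
\mu_\delta(A\times B)\leq(\mu(A)\mu(B))^\beta,\quad\text{where }\beta:=\frac1{2-2\delta}>\frac12,
\end{equation}
first for cylinder sets, and then by approximation for all Borel $A,B\subseteq\Omega$.

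\begin{prop}\label{prop: shift}
Let $H$ be a locally compactable subgroup of a compact metrizable group $K$. Let $f\colon\Omega\to K$ be Borel, with $f(\gamma x)\in f(x)H$ for all $\gamma\in\FF$ and almost all $x$. Then $f$ maps some set of positive measure into a single coset of $H$.
\end{prop}

\begin{proof}
We ignore invariant null sets. Fix $\varepsilon>0$ such that $\varepsilon':=(3+2\kappa)\varepsilon$ satisfies $(1+\kappa)\varepsilon'<1$. For $i=1,2$, put $h_i(x):=f(x)^{-1}f(\gamma_ix)\in H$.

Choose a compactly generated open subgroup $H_0\leq H$ which contains $h_1(x)$ and $h_2(x)$ for all $x$ outside a set of measure at most $\varepsilon$. Let $K_0$ be the closure of $H_0$ in $K$. Apply Lemma \ref{lem: gap} to $x\mapsto f(x)K_0$. After multiplying $f$ on the left by a constant, we may assume that $f(x)\in K_0$ outside a set of measure at most $\kappa\varepsilon$. Call $x$ {\em good} if $f(x)\in K_0$ and $h_1(x),h_2(x)\in H_0$.

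Let $O$ be the open normal subgroup of $H_0$ generated by a neighborhood given by Lemma \ref{lem: SIN}. Let $Q$ be the closure of $O$ in $K$. Then $Q$ is normal in $K_0$.

\begin{claim}
$E_{Q/(H\cap Q)}\leq_B E_0$.
\end{claim}

\begin{proof}[Proof of claim]
The group $O$ is generated by a compact conjugation invariant set, so its conjugacy classes are relatively compact. By Fact \ref{fact: groups}(2), its commutators lie in a compact subgroup of $O$. This subgroup is closed in $K$, so it also contains all commutators of $Q$. Therefore $H\cap Q$ is normal in $Q$. It is locally compactable, being closed in $H$. Apply Theorem \ref{thm: hyperfinite} with $N=H\cap Q$.
\end{proof}

\begin{claim}
The map $g(x):=f(x)Q$ is constant on a set of positive measure.
\end{claim}

\begin{proof}[Proof of claim]
The Borel maps $x\mapsto h_i(x)O$ take countably many values, so they can be approximated in measure by maps depending on finitely many coordinates. Hence, for small enough $\delta$, we have $h_i(x)O=h_i(x')O$ for $i=1,2$ outside a set of $\mu_\delta$-measure at most $\varepsilon$. Let $P$ be the set of pairs $(x,x')$ of good points for which these two equalities hold. Then $\mu_\delta(P)\geq1-\varepsilon'$.

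Put $\Phi(x,x'):=f(x)f(x')^{-1}Q$. If $(x,x')\in P$, then $h_i(x)h_i(x')^{-1}\in O$ and $f(x')$ normalizes $Q$. So
$$\Phi(\gamma_ix,\gamma_ix')=f(x)h_i(x)h_i(x')^{-1}f(x')^{-1}Q=\Phi(x,x').$$
By Lemma \ref{lem: gap} and the choice of $\varepsilon$, the map $\Phi$ takes one value $kQ$ on a subset of $P$ of positive measure. On this subset, $g(x)=kg(x')$.

Suppose that $g_*\mu$ has no atoms. Given $t>0$, partition $K/Q$ into finitely many Borel sets $B_j$ with $b_j:=g_*\mu(B_j)\leq t$, and put $a_j:=g_*\mu(kB_j)$. By (\ref{eq: hyper}) and the Cauchy--Schwarz inequality,
$$\mu_\delta\{g(x)=kg(x')\}\leq\sum_j(a_jb_j)^\beta\leq t^{\beta-1/2}\sum_j(a_jb_j)^{1/2}\leq t^{\beta-1/2}.$$
Letting $t\to0$ gives a contradiction.
\end{proof}

By the second claim, there is $k_0\in K$ such that $f^{-1}[k_0Q]$ has positive measure. Fix an enumeration of $\FF$. By ergodicity, for almost every $x$ there is a first $\gamma\in\FF$ with $f(\gamma x)\in k_0Q$; put $f'(x):=k_0^{-1}f(\gamma x)$. Then $f'$ takes values in $Q$, and it sends each orbit into one coset of $H\cap Q$.

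Let $\psi\colon\Omega\to2^\omega$ be the composition of $f'$ with a reduction from the first claim. For large $n$, the tail $\psi(x)\rest_{[n,\omega)}$ is preserved by $\gamma_1$ and $\gamma_2$ outside a set of measure less than $1/\kappa$. By Lemma \ref{lem: gap}, this tail is constant on a set of positive measure. That set is sent by $f'$ into one coset of $H\cap Q$. Since $f(x)\in k_0f'(x)H$, it is sent by $f$ into one coset of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: general}]
By Theorem \ref{thm: model}, we have $E\rest_Y\ \sim_B E_{K_Y/H}$. If this relation is essentially countable, then it is Borel, and so is $H$. By Proposition \ref{prop: lc}, $H$ is locally compactable. The free part of $\Omega$ is conull, so Proposition \ref{prop: shift} applies to any Borel reduction of $E_{\infty T}$ to $E_{K_Y/H}$. It yields an orbit of positive measure, which is impossible as orbits are countable.
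\end{proof}

We have not determined which Borel cardinalities occur in the third case of Theorem \ref{thm: main}. Let $E_1$ be eventual equality on $(2^\omega)^\omega$. Solecki \cite{Sol09} proved that an abelian Borel subgroup of a Polish group is Polishable unless $E_1$ reduces to its coset relation. Together with Theorem \ref{thm: model}, this suggests the following.

\begin{question}
Let $Y$ be a block of $E_L$ such that $E_1\not\leq_B E_L\rest_Y$. Is $E_L\rest_Y$ Borel bireducible with the orbit relation of a Polish group action?
\end{question}

\appendix
\section{A proof of Lemma \ref{lem: HK}}\label{app}

We use the reflection theorem of Burgess \cite{Bur79}: an analytic equivalence relation on a Polish space which is disjoint from an analytic set of pairs is contained in a Borel equivalence relation disjoint from that set.

\begin{proof}[Proof of Lemma \ref{lem: HK}]
Let $Z$ be the underlying space, and write $E=\bigcup_nD_n$ with $D_n\subseteq Z^2$ compact. Let $f\colon Z\to W$ be a Borel reduction of $E$ to the orbit relation of a continuous action of $S_\infty$ on a Polish space $W$.

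By the reflection theorem, the orbit relation is contained in a Borel equivalence relation $F$ such that $f(z)\,F\,f(z')$ implies $z\,E\,z'$. Every nonempty section of the Borel set $\{(w,z):w\,F\,f(z)\}$ over a point $w$ is then an $E$-class, so it is $\sigma$-compact. By Fact \ref{fact: AK}, there are an invariant Borel set $W_0\supseteq f[Z]$ and a Borel map $g\colon W_0\to Z$ such that
$$g(\pi f(z))\,E\,z\quad\text{for all }z\in Z\text{ and }\pi\in S_\infty.$$

Let $\mathcal O$ be the countable basis of $S_\infty$ given by the finite partial injections. It is invariant under right translations. For $O\in\mathcal O$ and $w\in W_0$, let $C(O,w)$ be the smallest closed subset of $Z$ which contains $g(\pi w)$ for comeager many $\pi\in O$. It exists by second countability, and it is nonempty. It meets an open set $B$ if and only if $\{\pi\in O:g(\pi w)\in B\}$ is non-meager. So, by \cite[Theorem 16.1]{Kec95}, the map
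$$c_O(z):=C(O,f(z))$$
from $Z$ to the hyperspace of compact subsets of $Z$ is Borel. Moreover, $C(O,\pi w)=C(O\pi,w)$. Thus the countable set $\{c_O(z):O\in\mathcal O\}$ depends only on the $E$-class of $z$.

Fix $z\in Z$. The Borel sets $\{\pi:(z,g(\pi f(z)))\in D_n\}$ cover $S_\infty$, so one of them is comeager in some $O\in\mathcal O$. For such $n$ and $O$, we have $\{z\}\times c_O(z)\subseteq D_n$. For fixed $n$ and $O$, this inclusion is a Borel condition on $z$. Put $c(z):=c_O(z)$ for the first pair $(n,O)$ satisfying it, in a fixed enumeration.

The map $c$ is Borel, and $c(z)$ is a nonempty subset of $[z]_E$. Hence $c(z)=c(z')$ implies $z\,E\,z'$. In turn, $z\,E\,z'$ implies $c(z')\in\{c_O(z):O\in\mathcal O\}$. So $E$ is countably marked.
\end{proof}

\end{document}
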